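# Expanding cones and winning sets: Davenport's problem for matrices and for non-analytic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that weighted badly approximable points are hyperplane absolute winning on every nondegenerate manifold in Euclidean space, with no analyticity assumption. This solves a problem of Beresnevich, Nesharim and Yang. We prove the same for smooth nondegenerate manifolds of $m\times n$ matrices, with arbitrary weights. We also show that every lacunary sequence of group elements has a winning set of bounded trajectories on an irreducible arithmetic quotient. All these results follow from one criterion, which turns the expansion supplied by Shi's expanding cone into the winning property.

## 1. Introduction

Fix weights $\mathbf a\in\mathbb R_{>0}^m$ and $\mathbf b\in\mathbb R_{>0}^n$, each with sum 1. A real $m\times n$ matrix $Y$ belongs to $\mathbf{Bad}(\mathbf a,\mathbf b)$ if
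$$\inf_{p\in\mathbb Z^m,\ q\in\mathbb Z^n\setminus\{0\}}\ \max_i|(Yq-p)_i|^{1/a_i}\cdot\max_j|q_j|^{1/b_j}>0 .$$
Put
$$D=m+n,\qquad H=\operatorname{diag}(\mathbf a,-\mathbf b),\qquad u(Y)=\begin{pmatrix}I&Y\\0&I\end{pmatrix}.$$
Write $\lambda_1$ for the length of a shortest nonzero vector of a lattice. By [Kl, Theorem 2.5], $Y\in\mathbf{Bad}(\mathbf a,\mathbf b)$ if and only if $\inf_{t\in\mathbb N}\lambda_1(e^{tH}u(Y)\mathbb Z^D)>0$. The matrix $Y$ is *singular* if $\lambda_1(e^{tH}u(Y)\mathbb Z^D)\to0$.

Let $\mathrm{Pl}(Y)=u(Y)^{-1}(e_{m+1}\wedge\dots\wedge e_D)$. Up to sign, its coordinates are 1 and the minors of $Y$ of all sizes. A map $F$ from an open set $\Omega\subset\mathbb R^d$ to the $m\times n$ matrices is *nondegenerate at $x$* if, for some $\ell_0$, it is $C^{\ell_0}$ near $x$ and the partial derivatives of $\mathrm{Pl}\circ F$ at $x$ of orders $0,\dots,\ell_0$ span $\bigwedge^n\mathbb R^D$ (compare [KMW]). For vectors, that is, when $\min(m,n)=1$, this is the usual definition.

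Davenport's problem asks for badly approximable points on such manifolds. Its strong form asks whether they form a *hyperplane absolute winning* (HAW) set. The HAW property is local and is preserved by countable intersections and $C^1$ diffeomorphisms. It implies winning in Schmidt's game and full Hausdorff dimension [BFKRW, AGK].

### Previous results

*Vectors.* Full dimension was proved for planar curves by Badziahin and Velani [BV2], for analytic manifolds by Beresnevich [Be], and under finite smoothness by Yang [Ya]. Winning was proved for $C^2$ planar curves by An, Beresnevich and Velani [ABV], and for analytic curves by Beresnevich, Nesharim and Yang [BNY2]. Datta and Shao [DS] recently proved HAW for analytic manifolds. Removing analyticity is Problem 2 of [BNY2], and Zhao [Zh, §4] records the finitely smooth case as still open.

*Matrices.* Wu [Wu1] recently proved that $\mathbf{Bad}(\mathbf a,\mathbf b)$ is HAW in the whole matrix space, extending [BNY1]. Khalil [Kh] treated certain lines of square matrices with equal weights. For $m,n\ge2$ I know of no result that gives even one badly approximable matrix on a general nondegenerate manifold.

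*Bounded trajectories.* Kleinbock and Margulis [KM] proved full dimension for non-quasiunipotent flows. Wu [Wu2] proved HAW for Ad-diagonalizable flows, as conjectured in [AGK]. Kleinbock and Neckrasov [KN] proved full dimension for "quasi-rays" in a subcone of Shi's expanding cone.

### New results

**Theorem A.** *Let $F$ be nondegenerate at every point of $\Omega$. If $m,n\ge2$, assume also that $F$ is $C^\infty$. Then $F^{-1}(\mathbf{Bad}(\mathbf a,\mathbf b))$ is HAW in $\Omega$, for all weights.*

For vectors, no smoothness is needed beyond that in the definition of nondegeneracy. For $m,n\ge2$ the theorem is new even for polynomial curves. The proof also gives an upper bound for singular points.

**Theorem B.** *For $F$ as in Theorem A and any compact $\Omega_0\subset\Omega$, the set of $x\in\Omega_0$ with $F(x)$ singular has Hausdorff dimension less than $d$.*

For vectors this set was known to have measure zero [KW]. Dimension bounds for special curves are in [Kh].

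For the remaining results, let $\mathfrak g_{\mathbb Q}$ be a simple Lie algebra over $\mathbb Q$, and let $\mathfrak g_{\mathbb Z}\subset\mathfrak g_{\mathbb Q}$ be a lattice closed under the bracket. Let $G$ be a connected Lie group with finite centre, no compact factors, and Lie algebra $\mathfrak g=\mathfrak g_{\mathbb Q}\otimes\mathbb R$. Let $\Gamma$ be commensurable with the stabilizer of $\mathfrak g_{\mathbb Z}$. By Margulis's arithmeticity theorem, this covers all non-cocompact irreducible lattices in real rank at least two. A subset of $G/\Gamma$ is bounded exactly when $\lambda_1(\mathrm{Ad}(g)\mathfrak g_{\mathbb Z})$ is bounded below on its preimage in $G$.

Call a sequence $S_t\to\infty$ *lacunary* if $\sup_T\#\{t:T\le S_t<2T\}<\infty$.

**Theorem C.** *Let $(g_t)_{t\in\mathbb N}$ be any sequence in $G$ such that $\|\mathrm{Ad}\,g_t\|$ is lacunary. Then the set of $y\in G/\Gamma$ with $\{g_ty\}$ bounded is HAW.*

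The $g_t$ need not commute or be diagonalizable. In particular, Theorem C applies to every non-quasiunipotent flow. It is an analogue of the theorem of [BFK] on lacunary sequences of toral endomorphisms. The horocycle flow shows that lacunarity cannot be omitted.

Now let $U$ be the unipotent radical of a parabolic subgroup that projects onto no simple factor of $G$. Let $\mathfrak u$ be its Lie algebra, and let $\mathfrak a$ be the Lie algebra of a maximal split torus of that parabolic. Shi's *expanding cone* $\mathfrak a_{\mathfrak u}^+$ consists of the $h\in\mathfrak a$ whose eigenvalues on $V^U$ are positive for every nontrivial irreducible representation $V$. Shi [Shi] computed this cone. For $G=\mathrm{SL}_D(\mathbb R)$ and $U=\{u(Y)\}$, it contains every $H$ as above [Shi, Example 1.1].

**Theorem D.** *Let $\mathfrak c\subset\mathfrak a^+_{\mathfrak u}\cup\{0\}$ be a closed cone, and let $g_t\in\exp\mathfrak c$ be such that $\|\mathrm{Ad}\,g_t|_{\mathfrak u}\|$ is lacunary. For every $y\in G/\Gamma$, the set of $u\in U$ with $\{g_tuy\}$ bounded is HAW in $U$.*

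For these $\Gamma$ and $U$, this strengthens [KN] from full dimension to HAW. It also covers every ray of the whole expanding cone.

### Method

Shi uses the expanding cone to bound the covolumes of all rational subspaces from below, somewhere on a fixed ball. A winning strategy needs such bounds on tiny balls. There they can fail, because a subspace can be nearly invariant under the direction of fastest motion.

We show that such a failure produces a short vector in an auxiliary lattice. Quantitative nondivergence makes this rare, unless a failure has already occurred at a much coarser scale. The expanding cone excludes failure at the coarsest scale.

The reduction to fractal measures and the use of an auxiliary diagonal matrix come from [BNY1]. Here that matrix follows the direction of motion and is held fixed on each small ball, which is why analyticity is not needed. The Lie algebra step in §3 is in the spirit of the avoidance principle of [LMMS]. The final counting argument is of the type used in [PS, BV1].

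## 2. Tools

Balls are open and Euclidean, and $\|f\|_E=\sup_E\|f\|$. Let $\mathcal W$ be the set of vectors $v_1\wedge\dots\wedge v_k$, where $v_1,\dots,v_k$ is a basis of a primitive subgroup of $\mathbb Z^N$ and $0<k<N$. Group elements act on exterior powers in the usual way, and Lie algebra elements act as derivations.

Throughout, $\mu$ is a nonzero measure on $\mathbb R^d$ with compact support $K$, and $\mu$ is *Ahlfors regular* and *absolutely decaying*. This means that there is $\gamma>0$ such that, for $x\in K$ and small $r$:

- $\mu(B(x,r))\asymp r^{\dim K}$;
- the $\varepsilon r$-neighbourhood of any hyperplane contains a proportion $O(\varepsilon^\gamma)$ of the measure of $B(x,r)$.

We use three known results.

**(F1)** [BNY1, Proposition 11] A Borel subset of $\mathbb R^d$ that meets the support of every such $\mu$ is HAW. Applying this to $E\cup(\mathbb R^d\setminus\Omega)$, a Borel set $E\subset\Omega$ is HAW in $\Omega$ if it meets every such support contained in $\Omega$.

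**(F2)** [KRS, Theorem 2.1] There are nested finite Borel partitions of $K$ into *cubes* of levels $k=0,1,\dots$, such that each cube $Q$ of level $k$ has a centre $z\in K$ with
$$K\cap B(z,4^{-k}/6)\subset Q\subset B(z,2\cdot4^{-k}).$$
In particular $\mu(Q)\asymp4^{-k\dim K}$.

**(F3)** [KLW, Theorem 4.3] Let $B=B(x,r)$ with $x\in K$ and $r$ small, let $\tilde B=B(x,3^Nr)$, and let $h:\tilde B\to\mathrm{SL}_N(\mathbb R)$ be continuous. Suppose that, for each $w\in\mathcal W$, the map $f=hw$ satisfies $\|f\|_{K\cap B}\ge1$ and
$$\mu\{y\in B':\|f(y)\|<\varepsilon\|f\|_{K\cap B'}\}\le C\varepsilon^\alpha\mu(B')$$
for all $\varepsilon>0$ and all balls $B'\subset\tilde B$ centred on $K$. Then
$$\mu\{y\in B:\lambda_1(h(y)\mathbb Z^N)<\varepsilon\}\ll\varepsilon^\alpha\mu(B).$$
The implied constant depends only on $C,\alpha,N,\mu$.

The next two lemmas are variants of estimates in [KLW].

**Lemma 1.** *If $P$ is a polynomial map of degree at most $\ell$ and $B$ is a small ball centred on $K$, then $\|P\|_{K\cap B}\gg_{\ell,\mu}\|P\|_B$.*

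*Proof.* We use induction on $\ell$, the case $\ell=0$ being trivial. We may take $P$ scalar and rescale so that $B=B(x,1)$ and $\|P\|_B=1$. If $|P(x)|\ge1/2$ we are done.

Otherwise $\|\nabla P\|_{B(x,1/2)}\gg1$. By induction, $\|\nabla P(y)\|\ge c$ at some $y\in K\cap B(x,1/2)$. By absolute decay there is a constant $\beta>0$ such that, for $\rho<1/2$, some $z\in K\cap B(y,\rho)$ has distance at least $\beta\rho$ from the hyperplane $y+\nabla P(y)^\perp$. Then $|P(z)-P(y)|\ge c\beta\rho-O(\rho^2)$. Take $\rho$ to be a small constant. ∎

Call a $C^1$ map $f$ *$(\ell,\eta)$-polynomial* on a ball $B$ of radius $r$ if some polynomial map $P$ of degree at most $\ell$ satisfies
$$\|f-P\|_B+r\|\nabla f-\nabla P\|_B\le\eta\|P\|_B .$$

**Lemma 2.** *Given $\ell$ and $\mu$, there are $\eta,\alpha>0$ with the following property. Let $B=B(x,r)$ with $x\in K$ and $r$ small. Let $f$ be $(\ell,\eta)$-polynomial on every ball contained in $B(x,2r)$. Then*
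$$r\|\nabla f\|_B\ll\|f\|_B\ll\|f\|_{K\cap B},\tag{1}$$
$$\mu\{y\in B:\|f(y)\|<\varepsilon\|f\|_B\}\ll\varepsilon^\alpha\mu(B).\tag{2}$$

*Proof.* For small $\eta$, (1) follows from Lemma 1 and the equivalence of norms on polynomials. In the same way, $\|f\|_{B'}\gg\|f\|_{B''}$ whenever $B'\subset B''\subset B(x,2r)$ and the ratio of the radii is at least $1/100$. Iterating this gives
$$\|f\|_{B(z,s)}\gg(s/r)^C\|f\|_B\qquad(z\in B(x,3r/2),\ s\le r/2).$$

Let $Q$ be a cube of level $k$ that meets $B$, with centre $z$ and $4^{-k}\le r/8$. Apply (1) to $B(z,4^{-k}/6)$. This gives $y\in Q$ with $\|f(y)\|\gg\|f\|_{B(z,2\cdot4^{-k})}$. By the gradient bound, the same estimate holds throughout the cube of level $k+k_1$ containing $y$, where $k_1$ is a constant. So $\|f\|\gg(4^{-k}/r)^C\|f\|_B$ on a subcube carrying a fixed proportion of $\mu(Q)$.

The set in (2) misses this subcube as long as $(4^{-k}/r)^C$ exceeds a constant multiple of $\varepsilon$. Apply this at levels $k,k+k_1,k+2k_1,\dots$. A fixed proportion of the remaining measure is removed at least $c\log(1/\varepsilon)-O(1)$ times, which gives (2). ∎

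**Lemma 3.** *Let $\phi$ be a $C^\ell$ map into $\mathbb R^\nu$, with $\ell\ge1$, whose derivatives of orders $0,\dots,\ell$ at $x_0$ span $\mathbb R^\nu$. Let $f=\mathcal L\circ\phi$ with $\mathcal L$ linear, and let $P$ be the Taylor polynomial of $f$ of degree $\ell$ at $x$. Put $B=B(x,r)$. Then, as $r\to0$, uniformly in $\mathcal L$ and in $x$ near $x_0$,*
$$\|P\|_B\gg r^\ell\|\mathcal L\|,\qquad \|f-P\|_B+r\|\nabla f-\nabla P\|_B=o(r^\ell)\|\mathcal L\| .$$

*Proof.* Some derivative of $f$ at $x$ of order at most $\ell$ has norm $\gg\|\mathcal L\|$. This gives the first estimate. The second is Taylor's theorem. ∎

Lemma 3 applies, for some $\ell$, to every analytic $\phi$ on a ball with linearly independent coordinates.

## 3. Expansion implies winning

Let $\Omega$ be a ball meeting $K$. Let $\Phi_t:\Omega\to\mathrm{SL}_N(\mathbb R)$, $t\in\mathbb N$, be $C^1$ maps, and let $(S_t)$ be lacunary. We assume that there are $\sigma\in(0,1)$, $\ell$ and $C$ such that the following hold for all large $t$.

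**(S) Speed.** The matrices $S_t^{-1}(\partial_i\Phi_t)\Phi_t^{-1}$, $1\le i\le d$, are bounded by $C$. One of them, called $X_t$, is $C$-Lipschitz and has norm at least $1/C$ throughout $\Omega$.

**(R) Representation.** Either $X_t(x)$ always has rank one, or $\mathbb Z^N=\mathfrak g_{\mathbb Z}$ and $\Phi_t$ takes values in $\mathrm{Ad}\,G$.

**(P) Polynomial approximation.** Fix any $\eta>0$. If $t$ is large enough in terms of $\eta$, then $T\Phi_tw$ is $(\ell,\eta)$-polynomial on every ball in $\Omega$ of radius at most $S_t^{-\sigma/2}$. Here $w\in\mathcal W$ is arbitrary, and so is $T\in\mathrm{SL}_N(\mathbb R)$ with $\|T^{\pm1}\|\le S_t$.

**(E) Expansion.** We have $\|\Phi_tw\|_B\ge S_t^\sigma$ for every $w\in\mathcal W$ and every ball $B\subset\Omega$ of radius $S_t^{-\sigma}$.

**Theorem 4.** *Under these assumptions:*

1. *Some $x\in K\cap\Omega$ satisfies $\inf_t\lambda_1(\Phi_t(x)\mathbb Z^N)>0$.*
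2. *If $S_t=e^{\lambda t}$, then the set of $x\in K\cap\Omega$ with $\lambda_1(\Phi_t(x)\mathbb Z^N)\to0$ has Hausdorff dimension at most $\dim K-c$. Here $c>0$ depends only on $\mu,N,\sigma,\ell$.*

*Proof.* Take $\eta,\alpha$ from Lemma 2, and put
$$A=16N^3/\sigma,\qquad L=3N^4+1 .$$
Fix a cube $Q_0$ whose closure lies in $\Omega$. We will choose a large number $R_*$ and then discard finitely many $t$. Implied constants do not depend on $R_*$ or $t$.

In Steps 1 and 2 we fix $t$ and drop it from the notation. We write $\Lambda(x)=\Phi(x)\mathbb Z^N$ and consider parameters $R$ with $R_*\le R\le S^{(1-\sigma)/A}$. Call $x\in Q_0$ *$R$-frozen* if
$$\|\Phi w\|_{B(x,R^A/S)}\le R\quad\text{for some }w\in\mathcal W .$$

We attach two unit vectors $e,e'$ to each $x$.

- In the rank one case, write $X=\|X\|\,e\,e'^{\top}$.
- In the adjoint case, write $X=\operatorname{ad}Z$ and put $e=e'=Z/\|Z\|$.

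By (S), the projections $ee^\top$ and $e'e'^\top$ are uniformly Lipschitz in $x$. Define the symmetric matrix
$$T_e=R^{-3N^2}\bigl(I+(R^{3N^3}-1)ee^\top\bigr)\in\mathrm{SL}_N(\mathbb R),$$
and put
$$\mathcal T(x)=\{I,\ T_{e(x)}^{-1},\ T_{e'(x)}\},\qquad \delta_R(x)=\min_{T\in\mathcal T(x)}\lambda_1(T\Lambda(x)).$$
Every $T\in\mathcal T(x)$ satisfies $\|T\|\,\|T^{-1}\|\le R^{3N^3}\le S^{\sigma/2}$.

**Step 1. If $x$ is $R$-frozen, then $\delta_R(x)<1/R$.**

Write $\Lambda=\Lambda(x)$. We may assume $\lambda_1(\Lambda)\ge1/R$. By Minkowski's theorem, every unimodular lattice $\Lambda'$ and its dual satisfy
$$\lambda_1(\Lambda')^{N-1}\ll\lambda_1(\Lambda'^*).\tag{3}$$

Let $w$ witness that $x$ is frozen. Put $\omega=\Phi(x)w$, and let $W$ be the corresponding subspace. Then $R^{-(N-1)}\ll\|\omega\|\le R$, and (1) gives $\|X\omega\|\ll R^{1-A}$. The component of $X\omega$ orthogonal to $\omega$ has norm equal to $\|\omega\|$ times the Hilbert–Schmidt norm of $\mathrm{pr}_{W^\perp}X|_W$. Hence
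$$\|\mathrm{pr}_{W^\perp}X|_W\|\ll R^{N-A}.$$

Both $\Lambda\cap W$ and $\Lambda^*\cap W^\perp$ have covolume $\|\omega\|$. By (3) and Minkowski's second theorem, $W$ is spanned by vectors $v\in\Lambda$ of length $\ll R^N$, and $W^\perp$ is spanned by vectors $\zeta\in\Lambda^*$ of length $\ll R^{N^2}$. All such pairs satisfy
$$|\langle\zeta,Xv\rangle|\ll R^{N^2+2N-A}.\tag{4}$$

We claim that there is a nonzero vector $\xi$ with $\|\xi\|\le R^{2N^2}$ such that
$$\xi\in\Lambda^*,\ |\langle\xi,e\rangle|\le R^{-A/4}\qquad\text{or}\qquad\xi\in\Lambda,\ |\langle\xi,e'\rangle|\le R^{-A/4}.\tag{5}$$

In the rank one case, (4) gives $|\langle\zeta,e\rangle|\,|\langle v,e'\rangle|\le R^{-A/2}$. So $\xi=\zeta$ or $\xi=v$ works.

In the adjoint case, define $\xi$ by $\langle\xi,Y\rangle=\langle\zeta,[Y,v]\rangle$ for $Y\in\mathfrak g$. Since $[\Lambda,\Lambda]\subset\Lambda$, we have $\xi\in\Lambda^*$. Also $\|\xi\|\ll R^{N^2+N}$ and $\langle\xi,Z\rangle=\langle\zeta,Xv\rangle$. If $\xi$ vanished for all pairs $(v,\zeta)$, then $\Phi(x)^{-1}W$ would be a proper nonzero rational ideal of $\mathfrak g$. This is impossible, so the claim holds.

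In the second alternative of (5),
$$\|T_{e'}\xi\|\le R^{-N^2}+R^{3N^3-A/4}\le2R^{-N^2}<1/R .$$
In the first alternative, the same computation gives $\lambda_1(T_e\Lambda^*)\le2R^{-N^2}$. The lattice $T_e\Lambda^*$ is dual to $T_e^{-1}\Lambda$, so (3) gives $\lambda_1(T_e^{-1}\Lambda)<1/R$. This proves Step 1.

**Step 2. The inequality $\delta_R<1/R$ is rare away from $R^L$-frozen points.**

Assume $R^L\le S^{(1-\sigma)/A}$. Let $p$ and $q$ be the least integers with
$$4^{1-p}<R^{AL}/S,\qquad 4^{1-q}<R^{-A}/S.$$
For large $t$, the level $p$ exceeds that of $Q_0$. Let $E$ be the union of the level $q$ cubes in $Q_0$ that contain a point $x$ which is not $R^L$-frozen and has $\delta_R(x)<1/R$. We claim that
$$\mu(E\cap Q)\le C_1R^{-\alpha}\mu(Q)\quad\text{for every cube }Q\text{ of level }p.\tag{6}$$

If $Q$ meets $E$, it contains such a point $x$. Put $B=B(x,R^{AL}/S)$. Then $Q\subset B$ and $\mu(B)\ll\mu(Q)$. The radius of $B$ is at most $S^{-\sigma}$.

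Let $y\in E\cap Q$. Choose $y'$ in the same level $q$ cube, and $T'\in\mathcal T(y')$, with $\lambda_1(T'\Lambda(y'))<1/R$. Let $T$ be the corresponding member of $\mathcal T(x)$. By the Lipschitz bound,
$$\|TT'^{-1}-I\|\ll R^{3N^3}S^{-\sigma}\le S^{-\sigma/2}.$$
By (S) and Gronwall's inequality, $\|\Phi(y)\Phi(y')^{-1}-I\|\ll R^{-A}$, so
$$\|T\Phi(y)\Phi(y')^{-1}T^{-1}-I\|\ll R^{3N^3-A}.$$
Both errors are small. Therefore $\lambda_1(T\Lambda(y))<2/R$ for one of the three fixed matrices $T\in\mathcal T(x)$.

Since $x$ is not $R^L$-frozen, every $w\in\mathcal W$ satisfies
$$\|T\Phi w\|_B\ge\|T^{-1}\|^{-N}R^L\ge R.$$
By (P) and Lemma 2, the map $h=T\Phi$ satisfies the hypotheses of (F3) on $B$. Applying (F3) with $\varepsilon=2/R$ proves (6).

**Step 3. Descending through the scales.**

Put $R_{t,j}=S_t^{(1-\sigma)/(AL^j)}$ for $j\ge0$. For each pair $i=(t,j)$ with $j\ge1$ and $R_i\ge R_*$, Step 2 gives a set $E_i$ and levels $p_i<q_i$. Put $\varepsilon_i=C_1R_i^{-\alpha}$. For large $t$ there is at least one such pair, and we claim that
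$$x\in Q_0\setminus\bigcup_jE_{t,j}\quad\Longrightarrow\quad\lambda_1(\Phi_t(x)\mathbb Z^N)\ge R_*^{-L}.\tag{7}$$

Indeed, $R_{t,0}^A/S_t=S_t^{-\sigma}$ and $R_{t,0}<S_t^\sigma$. So by (E), $x$ is not $R_{t,0}$-frozen. If $x$ is not $R_{t,j-1}$-frozen and $x\notin E_{t,j}$, then $\delta_{R_{t,j}}(x)\ge1/R_{t,j}$. By Step 1, $x$ is then not $R_{t,j}$-frozen. The last index $j$ has $R_{t,j}<R_*^L$, which gives (7).

**Step 4. Avoiding all the sets $E_i$.**

Put $\theta=4^{-\alpha/(2A(L+1))}$. Since $4^{q_i-p_i}\asymp R_i^{A(L+1)}$, we have $\varepsilon_i\theta^{-(q_i-p_i)}\ll R_i^{-\alpha/2}$.

If $q_i=q$, then $S_t\asymp4^qR_i^{-A}$. By lacunarity, only $O(1)$ pairs $i$ have $q_i=q$ and $R_i$ in a given dyadic interval. Hence, for every $q$,
$$\Sigma_q:=\sum_{i:\,q_i=q}\varepsilon_i\,\theta^{-(q_i-p_i)}\ll R_*^{-\alpha/2}.\tag{8}$$
Choose $R_*$ so large that $\Sigma_q\le1-\theta$ for all $q$.

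Let $K_q=Q_0\setminus\bigcup_{q_i\le q}E_i$, which is a union of level $q$ cubes. We show by induction that $\mu(K_q)\ge\theta\mu(K_{q-1})$. If $q_i=q$, then (6) and the induction hypothesis give
$$\mu(E_i\cap K_{q-1})\le\mu(E_i\cap K_{p_i})\le\varepsilon_i\mu(K_{p_i})\le\varepsilon_i\theta^{-(q-p_i)}\mu(K_{q-1}).$$
Summing over $i$ completes the induction.

So we can choose $x_q\in K_q$ for every $q$. By (7) and continuity, any limit point $x$ of this sequence satisfies $\lambda_1(\Phi_t(x)\mathbb Z^N)\ge R_*^{-L}$ for all large $t$. This proves part 1.

**Step 5. The dimension bound.**

Suppose $S_t=e^{\lambda t}$, and put $\tau_t=\log_4S_t$. For large $R_*$, each interval $(p_{t,j},q_{t,j}]$ contains $[\tau_{t-1},\tau_{t+1}]$. Also $q_{t,j}\le2\tau_t+2$.

Let $x\in Q_0$ have a divergent trajectory. By (7), for each large $t$ it lies in some $E_{t,j}$. For large $k$, the corresponding intervals with $\tau_t\in[k,2k]$ cover $[k,2k]$. By Vitali's lemma, some disjoint subfamily has total length at least $k/3$. All its endpoints are at most $5k$.

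Let $G_k$ be the union of the sets $\bigcap_{i\in I}E_i$ over all families $I$ with these properties: the intervals are disjoint, have total length at least $k/3$, and have $q_i\le5k$. Then $x\in G_k$ for all large $k$. Successive applications of (6) give $\mu(\bigcap_{i\in I}E_i)\le\mu(Q_0)\prod_{i\in I}\varepsilon_i$. So by (8), for large $R_*$,
$$\mu(G_k)\le\mu(Q_0)\,\theta^{k/3}\prod_{q\le5k}(1+\Sigma_q)\le\mu(Q_0)\,\theta^{k/6}.$$
Thus $G_k$ is a union of $O(4^{5k\dim K}\theta^{k/6})$ cubes of level $5k$. This gives the bound on $Q_0$ with $c=\frac1{30}\log_4(1/\theta)$. Countably many such cubes $Q_0$ cover $K\cap\Omega$. ∎

Two observations simplify the verification of the hypotheses. First, (E) holds for small $\sigma$ if there are $\kappa,C>0$ with
$$\|\Phi_tw\|_{B(x,r)}\gg r^CS_t^\kappa\tag{9}$$
for all $w\in\mathcal W$ and all small balls $B(x,r)\subset\Omega$. Second, (P) is automatic for $C^\infty$ maps.

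**Lemma 5.** *Let $\Phi_t=\mathrm{Ad}(g_t\varphi)$, where $\varphi$ is $C^\infty$ near $\overline\Omega$ and $\|\mathrm{Ad}\,g_t\|\le S_t^C$. Then for every $\sigma$, (P) holds with some $\ell$.*

*Proof.* Let $f=T\Phi_tw$. There is $C'$, independent of $\ell$, such that $\|f\|\gg S_t^{-C'}\|w\|$ everywhere, while the derivatives of $f$ of order $\ell+1$ are $O_\ell(S_t^{C'}\|w\|)$. On a ball of radius at most $S_t^{-\sigma/2}$, the Taylor polynomial therefore has relative error $O_\ell(S_t^{2C'-\sigma(\ell+1)/2})$. Take $\ell>4C'/\sigma$. ∎

## 4. Proofs of Theorems C and D

For a representation $V$ of $G$, write $V=V^G\oplus V'$, where $V'$ is the sum of the nontrivial irreducible summands. Write $v'$ for the component of $v$ in $V'$.

For $V=\bigwedge\mathfrak g$ this decomposition is rational. No $w\in\mathcal W$ is $G$-fixed, because $\mathfrak g_{\mathbb Q}$ is simple. Hence
$$\|w'\|\gg1\qquad(w\in\mathcal W).\tag{10}$$

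Let $\pi_U$ be an $\mathfrak a$-equivariant projection of $V$ onto $(V')^U$ that vanishes on $V^G$. If $v'\neq0$, then the span of $Uv'$ contains a nonzero $U$-fixed vector, by Engel's theorem. As in [Shi, Lemma 3.1], it follows that
$$v'\ne0\quad\Longrightarrow\quad u\mapsto\pi_U(uv)\text{ is not identically zero on }U.\tag{11}$$

Both theorems are local. By (F1) and Theorem 4, it suffices to verify the hypotheses for $\Phi_t=\mathrm{Ad}(g_t\varphi)$ on a small ball $\Omega$, with the following choices.

- For Theorem C, $\varphi$ is an analytic chart of $G$ and $S_t=\|\mathrm{Ad}\,g_t\|$.
- For Theorem D, $\varphi(x)=\exp(x)g$ with $x\in\mathfrak u$ and $y=g\Gamma$, and $S_t=\|\mathrm{Ad}\,g_t|_{\mathfrak u}\|$.

The vectors $Z_i=(\partial_i\varphi)\varphi^{-1}$ form a basis of $\mathfrak g$ or $\mathfrak u$, respectively. The maps $S_t^{-1}\mathrm{Ad}(g_t)Z_i$ are uniformly bounded and uniformly Lipschitz, and one of them has norm $\gg1$ at the centre of $\Omega$. So (S) holds if $\Omega$ is small. Condition (R) is clear. By Lemma 5, it remains to prove (9) and the bound $\|\mathrm{Ad}\,g_t\|\le S_t^C$.

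**Proof of Theorem D.** Write $g_t=\exp h_t$ and take $V=\bigwedge\mathfrak g$. Since $\mathfrak c$ is a closed subcone of the expanding cone, every weight $\chi$ of $(V')^U$ satisfies $\chi(h_t)\gg\|h_t\|$. The centre of $\mathfrak u$ lies in $(V')^U$, so $\log S_t\asymp\|h_t\|$ for large $t$. Therefore $\|\mathrm{Ad}\,g_t\|\le S_t^C$ and
$$\|\Phi_t(x)w\|\gg S_t^\kappa\,\|\pi_U(\varphi(x)w)\| .$$
The map $x\mapsto\pi_U(\varphi(x)w)$ is a polynomial of bounded degree. By (10) and (11), its coefficient vector has norm $\gg1$. This gives (9). ∎

**Proof of Theorem C.** The bound on $\mathrm{Ad}\,g_t$ is trivial. Fix a decomposition of $\bigwedge\mathfrak g$ into irreducible summands, and let $V$ be one of them. For nonzero $v\in V$ and $T\in\operatorname{End}V$, the analytic map $T\varphi(\cdot)v$ is not identically zero. Compactness and Lemma 3 give
$$\|\Phi_tv\|_{B(x,r)}\gg r^C\,\|g_t|_V\|\,\|v\|.\tag{12}$$
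Here $\|g_t|_V\|\ge1$, since the determinant is 1.

Choose a simple ideal $\mathfrak g_1$ of $\mathfrak g$, depending on $t$, with $\|\mathrm{Ad}\,g_t|_{\mathfrak g_1}\|\gg S_t$. If $\mathfrak g_1$ acts nontrivially on $V$, it embeds equivariantly in $\operatorname{End}V$. In that case $\|g_t|_V\|\gg S_t^{1/\dim V}$.

Let $w\in\mathcal W$. The largest ideal of $\mathfrak g$ that annihilates $w$ is rational and proper, hence zero. So $\mathfrak g_1w\ne0$. The ideal $\mathfrak g_1$ has a basis with algebraic coordinates. By Liouville's inequality, $\|Zw\|\gg\|w\|^{-C}$ for some $Z$ in this basis. Thus $w$ has a component of norm $\gg\|w\|^{-C}$ in a summand on which $\mathfrak g_1$ acts nontrivially. By (12),
$$\|\Phi_tw\|_{B(x,r)}\gg r^C\max\bigl(\|w\|,\ S_t^\kappa\|w\|^{-C}\bigr)\ge r^CS_t^{\kappa/(C+1)}.$$
This is (9). ∎

## 5. Proofs of Theorems A and B

Now $G=\mathrm{SL}_D(\mathbb R)$ and $U=\{u(Y)\}$. In any representation, let $\pi^+$ be the spectral projection onto the positive eigenspaces of $H$. Since $H$ lies in the expanding cone, (11) gives
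$$v'\ne0\quad\Longrightarrow\quad Y\mapsto\pi^+(u(Y)v)\text{ is not identically zero.}$$
Every minor of $u(Y)$ is zero or, up to sign, a coordinate of $\mathrm{Pl}(Y)$. So for $w\in\bigwedge^k\mathbb R^D$ with $0<k<D$,
$$\pi^+(u(Y)w)=\mathcal L_w\,\mathrm{Pl}(Y),\quad\text{with }\mathcal L_w\text{ linear and }\|\mathcal L_w\|\gg\|w\|.\tag{13}$$

This suffices for vectors. For matrices the direction of motion need not have rank one. We therefore use the adjoint representation, and need a stronger statement.

### 5.1 Expansion in all representations

Put $\nu=\binom Dn$. Say that $Y_1,\dots,Y_M$ are in *general position* if any $\nu$ of the vectors $\mathrm{Pl}(Y_i)$ are linearly independent.

**Proposition 6.** *Let $m,n\ge2$. There is $M\ge2\nu$ with the following property. Suppose that $Y_1,\dots,Y_M$ are in general position, that $v$ lies in a finite-dimensional representation of $G$, and that $\pi^+(u(Y_i)v)=0$ for all $i$. Then $v$ is $G$-fixed.*

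We use Dynkin's classification ([Dy]; see also [Se, Table 1]). Suppose that a proper semisimple subalgebra $\mathfrak s\subset\mathfrak{sl}_D(\mathbb C)$ acts irreducibly on $\bigwedge^k\mathbb C^D$, where $2\le k\le D/2$. Then, up to duality, it appears in this table.

| $\mathfrak s$ | $\mathbb C^D$ | $k$ |
|---|---|---|
| $\mathfrak{so}_D$ | standard | $k<D/2$ |
| $\mathfrak{sl}_j$, $j\ge3$ | $\mathrm{Sym}^2\mathbb C^j$ | $2$ |
| $\mathfrak{sl}_j$, $j\ge5$ | $\bigwedge^2\mathbb C^j$ | $2$ |
| $\mathfrak{so}_{10}$ | half-spin, $D=16$ | $2,3$ |
| $E_6$ | $D=27$ | $2,3,4$ |

Step 2 below is the Kempf–Ness argument for filtered spaces, as used by Totaro [To].

*Proof.* Write $u_i=u(Y_i)$.

**Step 1. Positivity.** Let $W\subset\mathbb R^D$ be a proper nonzero subspace, represented by $w$. Let $\deg_iW$ be the largest eigenvalue of $H$ that occurs in $u_iw$. We always have $\deg_iW\ge-1$. By (13) and general position, $\deg_iW\le0$ for fewer than $\nu$ indices $i$. For the other indices, $\deg_iW$ is at least a positive constant depending only on $H$. So we can fix $M\ge2\nu$ such that
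$$\sum_i\deg_iW>0\quad\text{for all such }W.\tag{14}$$

**Step 2. A balanced inner product.** Order the standard basis so that the eigenvalues of $H$ are $h_1\le\dots\le h_D$. Let $\mathcal E_k$ be the span of the first $k$ basis vectors, and let $\omega_k$ be their wedge product. Put $c_k=h_{k+1}-h_k\ge0$ and
$$\Psi(g)=\sum_{i=1}^M\sum_{k=1}^{D-1}c_k\log\|gu_i^{-1}\omega_k\|\qquad(g\in G).$$

We show that $\Psi$ attains its minimum. Let $Z\ne0$ be symmetric and traceless, with eigenvalues $z_1\le\dots\le z_D$. Let $W_j$ be the span of its first $j$ eigenvectors.

Fix $i$. Any two complete flags have a common adapted basis. So there are a basis $f_1,\dots,f_D$ and a permutation $\tau$ with
$$W_j=\langle f_s:s\le j\rangle,\qquad u_i^{-1}\mathcal E_k=\langle f_s:\tau(s)\le k\rangle .$$
Then $\deg_iW_j=\sum_{s\le j}h_{\tau(s)}$. The $i$-th summand of the convex function $\rho\mapsto\Psi(e^{\rho Z})$ has slope at $+\infty$ equal to
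$$\sum_kc_k\sum_{\tau(s)\le k}z_s=-\sum_sz_sh_{\tau(s)}=\sum_{j<D}(z_{j+1}-z_j)\deg_iW_j .$$
By (14), the total slope is positive. Convexity and compactness of the unit sphere now give $\Psi(e^Z)\to\infty$ as $Z\to\infty$. Since $\Psi$ is left $\mathrm{SO}(D)$-invariant, it has a minimum point $g_0$.

Write $g_0u_i^{-1}=o_i\beta_i$, where $o_i\in\mathrm{SO}(D)$ and $\beta_i$ preserves the flag $(\mathcal E_k)$ and has positive diagonal. Put $H_i=o_iHo_i^{-1}$. Differentiating $\Psi(e^{\rho Z}g_0)$ at $\rho=0$ shows that $\sum_{i,k}c_k\,\mathrm{pr}_{o_i\mathcal E_k}$ is scalar. Since $H_i=h_DI-\sum_kc_k\,\mathrm{pr}_{o_i\mathcal E_k}$ is traceless, we obtain
$$\sum_iH_i=0 .$$

Give the representation an inner product for which symmetric matrices act self-adjointly. Each $\beta_i$ preserves $\ker\pi^+$. So $v_0=g_0v=o_i\beta_iu_iv$ lies in the sum of the nonpositive eigenspaces of $H_i$. The numbers $\langle H_iv_0,v_0\rangle$ are therefore nonpositive, and their sum is zero. Hence $H_iv_0=0$ for all $i$.

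**Step 3. The $H_i$ generate $\mathfrak{sl}_D$.** Let $\mathfrak s$ be the complex Lie algebra that they generate. Since $h_n<0<h_{n+1}$, the least eigenvalue of $H_i$ on $\bigwedge^n\mathbb C^D$ is simple. Its eigenvector is $g_0\mathrm{Pl}(Y_i)$.

If a subspace is $\mathfrak s$-invariant, so is its orthogonal complement, and each of these $M$ eigenvectors lies in one of the two. One of the two subspaces contains $\nu$ of the eigenvectors, so it is the whole space. Thus $\mathfrak s$ acts irreducibly on $\bigwedge^n\mathbb C^D$, and by duality on $\bigwedge^m\mathbb C^D$. In particular $\mathfrak s$ is semisimple.

Put $k=\min(m,n)$. One of $\pm H_1\in\mathfrak s$ has exactly $k$ positive eigenvalues and no zero eigenvalue. This rules out each row of the table. In the second and third rows, $y_1\ge\dots\ge y_j$ denote the eigenvalues on $\mathbb C^j$, which sum to zero.

- For $\mathfrak{so}_D$, the spectrum is symmetric, so $k=D/2$.
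- For $\mathrm{Sym}^2\mathbb C^j$: if $y_2>0$, then $2y_1$, $y_1+y_2$, $2y_2$ are positive. If $y_2<0$, then $2y_1$, $y_1+y_2$, $y_1+y_3$ are positive. So $k\ge3$.
- For $\bigwedge^2\mathbb C^j$: since $y_1+\dots+y_4\ge0$, one of $y_1+y_4$ and $y_2+y_3$ is positive. Then so are $y_1+y_2$ and $y_1+y_3$. So $k\ge3$.
- The half-spin weights $\frac12(\pm1,\dots,\pm1)$ form four orbits under the group generated by the sign changes on $\{1,2,3,4\}$ and $\{4,5\}$. Each orbit sums to zero. So $k\ge4$.
- Under $\mathfrak{sl}_3^3\subset E_6$, we have $27=(3,\bar3,1)\oplus(1,3,\bar3)\oplus(\bar3,1,3)$. So the weights split into nine triples with sum zero, and $k\ge9$.

Hence $\mathfrak s=\mathfrak{sl}_D(\mathbb C)$. So $v_0$ is $G$-fixed, and therefore so is $v$. ∎

### 5.2 Verification of the hypotheses

Both theorems are local. So we may assume that $\Omega$ is a small ball, and that $F$ is nondegenerate of a fixed order $\ell_0$ near $\overline\Omega$. We may take $\ell_0\ge2$: if $\ell_0=1$ in the vector case, then $F$ is a submersion and becomes linear after a $C^1$ change of coordinates. Arrange that $a_1$ and $b_1$ are the largest weights, and put $S_t=e^{(a_1+b_1)t}$.

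**(P) and (E) for vectors.** Take $N=D$ and $\Phi_t=e^{tH}u(F)$. Every $T\Phi_tw$ is a linear function of $\mathrm{Pl}\circ F$. So Lemma 3 gives (P) with $\ell=\ell_0$, for any $\sigma$. By (13) and Lemma 3,
$$\|\Phi_tw\|_{B(x,r)}\gg S_t^\kappa\,\|\mathcal L_w\,\mathrm{Pl}\circ F\|_{B(x,r)}\gg S_t^\kappa r^{\ell_0}.$$
This is (9).

**(P) and (E) for $m,n\ge2$.** Take $\mathbb Z^N=\mathfrak{sl}_D(\mathbb Z)$ and $\Phi_t=\mathrm{Ad}(e^{tH}u(F))$. Lemma 5 gives (P). For $V=\bigwedge\mathfrak g$, define the continuous semialgebraic function
$$\psi(Y_1,\dots,Y_M)=\min_{v\in V',\,\|v\|=1}\ \max_i\|\pi^+(u(Y_i)v)\| .$$
Let $\Delta(Y_1,\dots,Y_M)$ be the product of the determinants of all $\nu$-element subfamilies of the $\mathrm{Pl}(Y_i)$. By Proposition 6, $\psi=0$ implies $\Delta=0$. The Łojasiewicz inequality [BCR, Corollary 2.6.7] then gives $\psi\gg|\Delta|^C$ on bounded sets.

Given a small ball $B$ of radius $r$, we choose $x_1,\dots,x_M\in B$ one at a time. We require $\mathrm{Pl}(F(x_i))$ to have distance $\gg r^{\ell_0}$ from the span of any $\nu-1$ or fewer of its predecessors. To do this, take for each such span a unit linear functional that vanishes on it. By Lemma 3, the compositions of these functionals with $\mathrm{Pl}\circ F$ are within $o(r^{\ell_0})$ of polynomials of degree at most $\ell_0$ whose suprema on $B$ are $\gg r^{\ell_0}$. Boundedly many such polynomials are all comparable to their suprema at some common point of $B$, as one sees from their product. Take $x_i$ to be such a point.

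For $Y_i=F(x_i)$, each determinant in $\Delta$ has absolute value $\gg r^{\nu\ell_0}$. So $\psi\gg r^{C'}$. With (10) this gives
$$\|\Phi_tw\|_B\gg S_t^\kappa\max_i\|\pi^+(u(Y_i)w)\|\gg S_t^\kappa r^{C'},$$
which is (9).

**(S) and (R).** The logarithmic derivative of $e^{tH}u(F)$ in the $i$-th direction has upper right block $(e^{(a_j+b_k)t}\partial_iF_{jk})_{j,k}$, and its other blocks vanish. Since $F$ is $C^2$, condition (S) holds near any point where $\nabla F_{11}\ne0$. In the vector case this block is a single row or column, so $X_t$ has rank one. In the matrix case the second alternative of (R) holds.

**Proof of Theorem A.** Let $K\subset\Omega$ be as in (F1), and let $x\in K$. By nondegeneracy, the Taylor polynomial of $\nabla F_{11}$ at $x$ of degree $\ell_0-1$ is nonzero. By Lemma 1, its supremum on $K\cap B(x,r)$ is $\gg r^{\ell_0-1}$, while the Taylor remainder is $o(r^{\ell_0-1})$. So $\nabla F_{11}\ne0$ at some point of $K$.

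Apply Theorem 4(1) on a small ball around that point. It gives a point of $K$ in the Borel set $F^{-1}(\mathbf{Bad}(\mathbf a,\mathbf b))$. By (F1), this set is HAW. ∎

**Proof of Theorem B.** By compactness, it suffices to treat a closed ball $K\subset\Omega$. Let $\mu$ be Lebesgue measure on $K$. The parameters $\sigma$ and $\ell$ found above are valid on all of $\Omega$. So Theorem 4(2) gives a single $c>0$ such that the set of $x\in K$ with $F(x)$ singular and $\nabla F_{11}(x)\ne0$ has dimension at most $d-c$.

At a zero of $\nabla F_{11}$, nondegeneracy gives a derivative of $F_{11}$, of order between 1 and $\ell_0-1$, that vanishes there and has nonzero gradient. So these zeros lie in finitely many $C^1$ hypersurfaces and have dimension at most $d-1$. ∎
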